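# Approximate Multicommodity Flow in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute $(1-\varepsilon)$-approximate maximum, maximum weighted, maximum concurrent and minimum cost concurrent multicommodity flows in directed graphs in time $n^{\omega+o(1)}\varepsilon^{-4}$, for any number of commodities. Previous approximation schemes need cubic time on dense graphs with many commodities, even to estimate the optimal value. The exponent $\omega$ is optimal unless triangles can be detected polynomially faster than matrices can be multiplied.

## 1. Introduction

Let $G=(V,E)$ be a simple directed graph with $n$ vertices, $m$ edges, and positive integer capacities $u_e$ and costs $c_e$. We are also given a budget $B$, distinct commodity pairs $(s_i,t_i)$ with $s_i\neq t_i$, and numbers $d_i>0$, for $1\le i\le k$. All input numbers lie in $[n^{-O(1)},n^{O(1)}]$.

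A *flow* $f$ is a nonnegative weighting of $s_i$–$t_i$ walks. Write $|f_i|$ for the amount of commodity $i$, $f(e)$ for the load of edge $e$, and $c(f)=\sum_e c_ef(e)$. The flow is *feasible* if $f(e)\le u_e$ for all $e$ and $c(f)\le B$. We maximize one of

$$\text{SUM: }\ \sum_i |f_i|/d_i,\qquad\qquad \text{MIN: }\ \min_i |f_i|/d_i .$$

With a vacuous budget, SUM is maximum (weighted) multicommodity flow and MIN is maximum concurrent flow. With a budget, MIN is minimum cost concurrent flow. These are the four problems studied by Mądry [1].

### Best previous results

- Mądry [1], improving on Garg–Könemann [2], Fleischer and Karakostas, obtained time $\tilde O(mn\varepsilon^{-2})$ for the maximum problems and $\tilde O((m+k)n\varepsilon^{-2})$ for the concurrent ones. He asked whether the $mn$ barrier can be broken for maximum multicommodity flow.
- Chen, Graur and Sidford [3] obtained $m^{1+o(1)}k\varepsilon^{-1}$, extending Sherman's undirected result [4]. For concurrent flow, commodities with a common source can be merged. Kolmogorov [5] surveys these bounds as of November 2026 and gives a deterministic $m^{1+o(1)}k\varepsilon^{-2}$ algorithm.
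- In undirected graphs, faster algorithms are known for constant-factor approximation [6].

On dense graphs with $\Omega(n)$ sources, all of these $(1-\varepsilon)$-approximation bounds are at least cubic.

### New results

Let $\omega$ be the matrix multiplication exponent, and let $1/n\le\varepsilon<1$.

**Theorem 1.** For either objective, a randomized algorithm computes in time
$$n^{\omega+o(1)}\varepsilon^{-4}$$
a flow that is, with high probability, feasible and $(1-\varepsilon)$-optimal. It lists all values $|f_i|$ and all loads $f(e)$, to relative precision $n^{-C}$ for any constant $C$. The walks are stored implicitly. Given $i$, a walk of commodity $i$ can be sampled in proportion to its weight in time $n^{1+o(1)}\varepsilon^{-2}$.

Listing each commodity's edge flows separately can take $\Omega(kn)$ space [1]. Grouped by source, however, a solution can be written out in subcubic time.

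**Theorem 2.** With high probability, in time $n^{2+1/(4-\omega)+o(1)}\varepsilon^{-O(1)}$ one can compute a feasible $(1-\varepsilon)$-optimal solution explicitly. For each source $s$, the output lists the nonzero edge values of a single-source flow that delivers all commodities with $s_i=s$.

With $\omega<2.372$ [7], the two exponents are below $2.372$ and $2.615$. With the recently announced bound $\omega\le 9/4$ [8], they are at most $9/4$ and $18/7$.

For $\varepsilon=n^{-o(1)}$, Theorem 1 breaks the $mn$ barrier whenever $m\ge n^{\omega-1+\Omega(1)}$, which answers Mądry's question in that range. The earlier bounds remain better for very sparse graphs, few commodities, or very small $\varepsilon$.

**Proposition 3.** If maximum multicommodity flow can be approximated within any finite factor in time $O(n^{\omega-\delta})$, then triangles can be detected in time $O(n^{\omega-\delta}+n^2)$.

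*Proof.* Given a graph, make three copies $v_1,v_2,v_3$ of each vertex $v$. For each ordered adjacent pair $(v,w)$, add unit-capacity edges $v_1w_2$ and $v_2w_3$ and a commodity $(v_1,w_3)$. The optimum is positive exactly when there is a triangle. ∎

### Method and credit

We first write the vertices on a short *tape*, so that the walks of a near-optimal flow can be read with little head movement. We then describe all such walks by a grammar and pack its derivations by nested doubling. At scale $s$, this takes about $n/s$ products of matrices of bandwidth $s$, at a total cost of about $n^2s^{\omega-2}\le n^\omega$.

The nested packing procedure is the main new idea. The following ideas are borrowed.

- Routing by path counts comes from [9, 10], and encoding rounded lengths in matrix products from [11].
- Measuring edges by their length in an expander-based vertex order comes from [12]. A related cost-preserving construction, which loses $n^{o(1)}$ in congestion, appears in [13].
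- The tape uses the cut-matching game [14, 15] and a separator-improvement step as in [16]. As in [1], we only preserve the paths of one fixed optimum.
- The outer loop is multiplicative weights [2, 17], which is known to tolerate congestion slack [6].

We use three standard tools.

- **(T1)** Integral minimum cost flows and optimal dual potentials can be computed in almost-linear time, for polynomially bounded integer data [18].
- **(T2)** Dynamic trees [19] list the endpoints and weights of a path decomposition of a flow in near-linear time. They also cancel cycles in near-linear total time, as in [20].
- **(T3)** Two $s\times s$ matrices of $L$-bit integers can be multiplied in time $s^{\omega+o(1)}\tilde O(L)$.

From now on $\varepsilon\le1/10$ and $\gamma=\exp(\varepsilon)$. It suffices to prove ratios $1-O(\varepsilon)$. Auxiliary notation is local to each section, except that Section 5 refers to Section 3.

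## 2. Two lemmas and the proof of Theorem 1

A *tape* is a word $\sigma_1\cdots\sigma_N$ over $V$. A *trace* of a walk $v_0,\dots,v_t$ is a sequence of positions $x_0,\dots,x_t$ with $\sigma_{x_j}=v_j$. Its *span* is $\sum_j|x_j-x_{j-1}|$. The span of a walk is the least span of any of its traces.

**Lemma 4 (tape).** In time $n^{2+o(1)}$ one can construct a random tape in which each vertex occurs at most $\operatorname{polylog} n$ times, and a number $W=\tilde O(n/\varepsilon)$, with the following property. Fix a feasible flow $f$ supported on $n^{O(1)}$ simple paths. With high probability there is a flow $f'$ on walks of span at most $W$ such that
$$|f'_i|=|f_i|,\qquad f'(e)\le f(e)+\varepsilon u_e,\qquad c(f')\le(1+\varepsilon)c(f).$$

The second lemma concerns two kinds of *resources*. An *arc* $a$ has a length $\ell_a$, and a *request* $q$ has a price $p_q$. Each resource has a capacity and an ordered pair of distinct endpoints in $V$. There are $\tilde O(1/\varepsilon)$ resources per pair, and all numbers lie in $[n^{-O(1)},n^{O(1)}]$.

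Here a flow $g$ weights pairs consisting of a request and a walk of arcs between its endpoints. We write $g(a)$ for the total use of resource $a$, and $u_a$ for its capacity.

**Lemma 5 (blocking).** Given such a tape and $W$, in time $n^{\omega+o(1)}\varepsilon^{-2}$ one can compute a flow $g$ and a set of *dead* resources such that, for a known $\kappa=n^{o(1)}$:

- **(B1)** Every walk serving $q$ has length at most $\gamma p_q$.
- **(B2)** Every resource has $g(a)\le u_a$, and every dead resource has $g(a)\ge u_a/\kappa$.
- **(B3)** If $q$ is not dead, then every walk between its endpoints of span at most $W$ and length at most $p_q$ contains a dead arc.

The numbers $g(a)$ are computed to relative precision $n^{-C}$. A walk of a given request can be sampled in time $n^{1+o(1)}\varepsilon^{-2}$.

### Proof of Theorem 1

Apply Lemma 4 to a basic optimal solution of the path LP, which uses at most $m+k+1$ simple paths. Assume that its conclusion holds.

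We give a procedure that either fails or returns a feasible flow of value $1-O(\varepsilon)$, and that does not fail if $\mathrm{OPT}\ge\gamma^6$. Since OPT is zero or lies in $[n^{-O(1)},n^{O(1)}]$, binary search over a common scaling of the $d_i$ then proves the theorem.

**The procedure.** Start with $f=0$. Put $y_e=f(e)/u_e$, $y_0=c(f)/B$ and $x_i=|f_i|/d_i$. Define
$$\mathcal C=\log_\gamma\sum_{e\in E\cup\{0\}}\gamma^{y_e},\qquad \pi_e=\gamma^{y_e-\mathcal C}.$$
For SUM, put $\mathcal S=\sum_ix_i$ and $\rho_i=1$. For MIN, put $\mathcal S=-\log_\gamma\sum_i\gamma^{-x_i}$ and $\rho_i=\gamma^{\mathcal S-x_i}$. In both cases $f/\mathcal C$ is feasible and has value at least $\mathcal S/\mathcal C$.

In each iteration, for $j\ge1$, create arcs $(e,j)$ of capacity $u_e$ and requests $(i,j)$ of capacity $d_i$, with
$$\ell_{e,j}=\gamma^j\,\frac{\pi_e+\varepsilon/m}{u_e}+\frac{\pi_0c_e}{B},\qquad p_{i,j}=\gamma^{-j}\frac{\rho_i}{d_i}.$$
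Omit arcs longer than $\max_i 1/d_i$ and requests cheaper than $\min_e\varepsilon/(mu_e)$. This leaves $O(\varepsilon^{-1}\log n)$ copies of each. Regard omitted resources as not dead. Then (B3) still holds, since an omitted arc is longer than every price and an omitted request is cheaper than every arc.

Obtain $g$ from Lemma 5 and let $\mathrm{Rev}=\sum_qp_qg(q)$. By (B1),
$$\sum_{\text{arcs }a}\ell_ag(a)\le\gamma\,\mathrm{Rev}.\tag{1}$$
If $\mathrm{Rev}<1/(3\kappa)$, fail. Otherwise add $\eta g$ to $f$, where $\eta=\min\{1,B/c(g)\}$. Let $\Sigma$ be the sum of $\eta\,\mathrm{Rev}$ over the iterations so far. Once $\Sigma\ge\Sigma_0:=\varepsilon^{-2}\ln(m+k+1)$, return $f/\mathcal C$.

**No failure when $\mathrm{OPT}\ge\gamma^6$.** Scale down the flow from Lemma 4. This gives a flow $f^*$ on walks of span at most $W$, with $f^*(e)\le\gamma^{-5}u_e$ and $c(f^*)\le\gamma^{-5}B$. We may take $\sum_i|f_i^*|/d_i=1$ for SUM, and $|f_i^*|=d_i$ for all $i$ for MIN. In both cases $|f_i^*|\le d_i$ and $\sum_i\rho_i|f_i^*|/d_i=1$.

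Let $\ell'_e$ be the length of the first copy of $e$ that is not dead, and define $p'_i$ likewise. We have $\ell_{e,j+1}-\ell_{e,j}\le(\gamma-1)\ell_{e,j}$ and $p_{i,j}-p_{i,j+1}\le\varepsilon p_{i,j}$. Telescoping over dead copies and using (B2) and (1),
$$\sum_ef^*(e)\ell'_e\le\gamma^{-4}(1+\varepsilon)+(\gamma-1)\kappa\gamma\,\mathrm{Rev}\le\gamma^{-3}+2\varepsilon\kappa\,\mathrm{Rev},$$
$$\sum_i|f^*_i|p'_i\ge\gamma^{-1}-\varepsilon\kappa\,\mathrm{Rev}.$$
By (B3), every walk of commodity $i$ in $f^*$ has $\ell'$-length greater than $p'_i$. Hence $3\varepsilon\kappa\,\mathrm{Rev}\ge\gamma^{-1}-\gamma^{-3}\ge1.4\,\varepsilon$, and the procedure does not fail.

**Quality.** If numbers $t_j\in[0,1]$ sum to $t$, then
$$\frac{\gamma^t-1}{\varepsilon}=\int_0^t\gamma^s\,ds\le\sum_jt_j\gamma^j,\qquad \frac{1-\gamma^{-t}}{\varepsilon}\ge\sum_jt_j\gamma^{-j}.$$
Apply these bounds to the fractions of the copies' capacities used by $\eta g$. Together with $\ln z\le z-1$ and $\Delta y_0\le1$, they give
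$$\Delta\mathcal C\le\sum_e\pi_e\frac{\gamma^{\Delta y_e}-1}{\varepsilon}\le\gamma\eta\sum_a\ell_ag(a)\le\gamma^2\eta\,\mathrm{Rev},$$
$$\Delta\mathcal S\ge\sum_i\rho_i\frac{1-\gamma^{-\Delta x_i}}{\varepsilon}\ge\eta\,\mathrm{Rev}.$$
So $\mathcal C\le\varepsilon\Sigma_0+\gamma^2\Sigma$ and $\mathcal S\ge\Sigma-\varepsilon\Sigma_0$ throughout. The returned value is at least $(1-\varepsilon)/(\gamma^2+\varepsilon)$.

**Time.** At most $3\kappa\Sigma_0+1$ iterations have $\eta=1$. Each other iteration increases $y_0$ by 1, and $y_0\le\mathcal C\le2\Sigma_0$ before the last iteration. Thus Lemma 5 is called $n^{o(1)}\varepsilon^{-2}$ times.

Loads are known only to relative error $n^{-C}$. Since all $x_i$ and $y_e$ are polynomially bounded, this perturbs lengths, prices and step sizes by factors $1\pm n^{-C'}$, with $C'$ as large as we wish. The slack in the failure test and in $1-O(\varepsilon)$ absorbs these factors. To sample a walk, first sample an iteration and a request. ∎

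## 3. Proof of the blocking lemma

Let $b=\lceil\sqrt{\log_2n}\,\rceil$ and $r=2^b$. Let $D$ be least with $r^D>W$. Put $h=bD$ and $P=\lceil6h/\varepsilon\rceil+3$. Then $D=O(\sqrt{\log n})$, so both $r$ and $(\log n)^{O(D)}$ are $n^{o(1)}$.

### 3.1 A grammar for walks

A *scale* $\tau$ is a power of two in $[\ell_{\min}/P,\,2^{h+1}\ell_{\max}]$. There are $O(\log n)$ scales. A *symbol* $(i,x,y,\lambda)$ consists of:

- a *rank* $0\le i\le h$;
- tape positions $x,y$ with $|x-y|<2^i$;
- a *nominal length* $\lambda\in\{0,\tau,\dots,P\tau\}$, for some scale $\tau$.

Each symbol $(i,x,x,0)$ has a rule producing the empty walk. The other rules are
$$(i,x,y,\lambda)\ \to\ (i-1,x,x',\lambda_1)\quad a\quad(i-1,y',y,\lambda_2).\tag{2}$$
There is one such rule for each arc $a$ from $\sigma_{x'}$ to $\sigma_{y'}$ with $|x'-y'|<2^i$, and each scale $\tau$ with
$$\lambda/\tau=\lceil\lambda_1/\tau\rceil+\lceil\ell_a/\tau\rceil+\lceil\lambda_2/\tau\rceil\le P.$$

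**Claim 6.** Every walk derived from $(i,x,y,\lambda)$ goes from $\sigma_x$ to $\sigma_y$ and has length at most $\lambda$. Conversely, suppose a walk of length $\ell$ has a trace from $x$ to $y$ of span less than $2^i$. Then it is derived from some $(i,x,y,\lambda)$ with $\lambda\le(1+\varepsilon/h)^i\ell$.

*Proof.* The first part holds because lengths are only rounded up.

For the second, use induction on $i$. Empty walks are immediate, and they are the only case when $i=0$. Otherwise, let $a$ be the last arc whose preceding prefix has span less than $2^{i-1}$. The suffix after $a$ also has span less than $2^{i-1}$. Derive both by induction, and put $\lambda'=\lambda_1+\ell_a+\lambda_2$.

Take the scale with $\lambda'\le(P-3)\tau<2\lambda'$. The three ceilings sum to at most $P$, and $\lambda\le\lambda'+3\tau\le(1+\varepsilon/h)\lambda'$. ∎

We now group the ranks into stages. For $0\le j\le D$, an *item of stage $j$* is a symbol of rank $jb$ that derives at least one walk.

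For $j\ge1$, a *recipe* of such an item is a derivation tree cut off at rank $(j-1)b$, whose unexpanded symbols are all items. Its *ingredients* are these items and the arcs in the tree, counted with multiplicity. An item of stage 0 has one recipe, with no ingredients.

Stage $D+1$ has a single item, the *root*. For each request $q$ and each item $X=(h,x,y,\lambda)$ such that $q$ has endpoints $(\sigma_x,\sigma_y)$ and $\lambda\le\gamma p_q$, the root has a recipe with ingredients $q$ and $X$.

Write $\mathcal R(X)$ for the recipes of $X$, and $\mu(Y,R)$ for the multiplicity of ingredient $Y$ in recipe $R$. A recipe uses $O(r)$ rules. Hence the number of recipes plus their total number of ingredients is bounded by a known integer $Q=n^{O(r)}$.

### 3.2 Nested doubling

Each recipe $R$ has an integer counter $z_R$, which will be stored implicitly. Define the amounts *produced* and *ordered* by
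$$z_X=\sum_{R\in\mathcal R(X)}z_R,\qquad o_Y=\sum_Rz_R\,\mu(Y,R),\qquad o_{\rm root}=\infty.$$
Here $X$ is an item, and $Y$ is a non-root item or a resource. The definitions imply:

$(*)$ If $z_X\le2o_X$ for all items, then the largest recipe counter of stage $j$ is at most $2Q$ times the largest of stage $j+1$.

**Initialization.** Give each root recipe the value $Q^{D+1}$. For $j=D,\dots,0$, give each recipe of each stage-$j$ item $X$ the value $\lceil o_X/|\mathcal R(X)|\rceil$. By induction, either $o_X=0$ or $o_X\ge Q^{j+1}$. Therefore $o_X\le z_X\le2o_X$.

By $(*)$, every resource starts with $o_a<(2Q)^{2D+3}$. Put $M=(2Q)^{2D+3}/\min_au_a$, and let $T$ be least with $2^T>(2Q)^{D+1}\cdot2M\max_au_a$. Then $T=O(rD\log n)$.

**The algorithm.** A resource is dead once $o_a\ge Mu_a$. Items are declared dead by the procedure below, and death is permanent. A recipe is *live* if none of its ingredients is dead. We run Fill$(D+1)$.

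> **Fill$(j)$.** For rounds $t=0,\dots,T$:
>
> 1. Select every live recipe of every stage-$j$ item $X$ with $z_X<o_X$. Simultaneously add $2^t$ to the counters of all selected recipes.
> 2. If $j>0$, call Fill$(j-1)$.
>
> After the last round, declare dead every stage-$j$ item with $z_X<o_X$.

**Claim 7.** At all times:

1. $o_X/2\le z_X\le2o_X$ for every non-root item $X$.
2. $o_a\le2Mu_a$ for every resource $a$.
3. A dead item has no live recipe.

*Proof.* Only initially positive counters are ever increased. Indeed, a selected recipe belongs to an item with $o_X>0$. By induction on time, $o_X$ was positive initially, and so were the counters of all its recipes.

During one call of Fill$(j)$, the orders $o_X$ of stage $j$ are fixed, the amounts $z_X$ only grow, and the dead set only grows. So a recipe selected in round $t$ was also selected in rounds $0,\dots,t-1$. Before round $t$, its counter is at least $1+(2^t-1)=2^t$. Consequently, *one execution of step 1 at most doubles any $z_R$, $z_X$ or $o_Y$.*

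The amount $z_X$ grows only when $z_X<o_X$, so $z_X\le2o_X$. Similarly, $o_a$ grows only when $o_a<Mu_a$, which gives (2).

For an item $X$ of stage $j$, the order $o_X$ grows only in step 1 of stage $j+1$, and only if $X$ is not dead. Just before that step we have $z_X\ge o_X$. This is because the inequality holds initially, holds for surviving items after each Fill$(j)$, and every earlier increase of $o_X$ was followed by Fill$(j)$. So $o_X\le2z_X$ afterwards, which gives (1).

Every root recipe contains a request, so by (2) its counter is at most $2M\max_au_a$. By $(*)$, all recipe counters stay below $2^T$. Hence nothing is selected in round $T$. An item that still has $z_X<o_X$ therefore has no live recipe, which gives (3). ∎

### 3.3 The flow

Take each root recipe $R$ with weight $z_R$. Expand each occurrence of an item $X$ independently, using recipe $R\in\mathcal R(X)$ with probability $z_R/z_X$. Any item reached has $o_X>0$, and hence $z_X>0$. This defines a weighting of request–walk pairs. Let $g$ be this weighting divided by $2^{D+1}M$. Claim 6 gives (B1).

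Let $y_Y$ be the weighted expected number of occurrences of $Y$ before the division. Put $\theta_X=y_X/z_X$, with $\theta_X=1$ for the root and whenever $z_X=0$. Then
$$y_Y=\sum_X\theta_X\sum_{R\in\mathcal R(X)}z_R\,\mu(Y,R).\tag{3}$$
Thus $y_Y/o_Y$ is a weighted average of the values $\theta_X$ of the items using $Y$. By Claim 7(1) and downward induction, $|\log_2\theta_X|\le D+1-j$ at stage $j$.

Stage 0 uses no resources, so $2^{-D}o_a\le y_a\le2^Do_a$ for every resource. With Claim 7(2), this gives (B2) for $\kappa=2^{2D+1}$.

Suppose a request and a walk violate (B3). By Claim 6 they have a derivation from the root that contains no dead resource. By Claim 7(3) and upward induction on stages, no item in this derivation is dead. But the root is declared dead at the end. This contradiction proves (B3).

### 3.4 Implementation

The root has $\tilde O(n^2\varepsilon^{-2})$ recipes and runs $T+1=n^{o(1)}$ rounds, so we handle it explicitly. At the other stages we maintain only $z_X$, $o_Y$ and the dead set. All these numbers have $n^{o(1)}$ bits.

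Fix a stage $j\ge1$. Give each possible ingredient $Y$ a variable $\chi_Y$, and put
$$F_X(\chi)=\sum_{R\in\mathcal R(X)}\prod_Y\chi_Y^{\mu(Y,R)}.$$
Set $\chi_Y=0$ for dead $Y$ and $\chi_Y=1$ otherwise. Suppose a round adds $\delta_X$ to every live recipe of $X$. Then
$$\Delta z_X=\delta_XF_X,\qquad \Delta o_Y=\chi_Y\,\frac{\partial}{\partial\chi_Y}\sum_X\delta_XF_X.\tag{4}$$

**Evaluating $F$.** Start with the values $\chi$ at rank $(j-1)b$, using zero for symbols that are not items, and proceed one rank at a time. For rank $i$ and scale $\tau$, form matrices over $\mathbb Z[\xi]/(\xi^{P+1})$:
$$U[x,x']=\sum_\lambda\operatorname{value}(i-1,x,x',\lambda)\,\xi^{\lceil\lambda/\tau\rceil},\qquad A[x',y']=\sum_{a:\,\sigma_{x'}\to\sigma_{y'}}\chi_a\,\xi^{\lceil\ell_a/\tau\rceil},$$
where $A[x',y']=0$ if $|x'-y'|\ge2^i$. The rules of scale $\tau$ contribute the coefficient of $\xi^\alpha$ in $((UA)U)[x,y]$ to the value of $(i,x,y,\alpha\tau)$. An empty rule contributes 1.

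These matrices have bandwidth $O(s)$, where $s=\min\{r^j,N\}$. Each product therefore consists of $O(N/s)$ products of $s\times s$ blocks. Pack each polynomial into an integer of $n^{o(1)}/\varepsilon$ bits and use (T3). The evaluation takes time
$$Ns^{\omega-1}n^{o(1)}/\varepsilon.\tag{5}$$

**Evaluating the derivatives.** Apply the chain rule backwards through the same computation. For a product $UV$, let $Z[x,y]$ be the polynomial whose $\xi^{P-\alpha}$ coefficient is the derivative of $\sum_X\delta_XF_X$ with respect to the $\xi^\alpha$ coefficient of $(UV)[x,y]$. In the same encoding, this product contributes $ZV^\top$ to the derivatives for $U$, and $U^\top Z$ to those for $V$. These are again banded products, and all other operations are additions. So all of (4) is computed within (5).

**Total time.** Stage $j$ runs $(T+1)^{D+2-j}=r^{D-j}n^{o(1)}$ rounds in total. Since $\omega\ge2$, we have $s^{\omega-1}/r^j\le N^{\omega-2}$. As $r^D\le rW$, stage $j$ costs at most
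$$r^DN^{\omega-1}n^{o(1)}/\varepsilon=n^{\omega+o(1)}\varepsilon^{-2}.$$

The same computations identify the items (bottom-up) and perform the initialization (top-down). We count the initialization as one more round of each stage, and we store the data of all rounds.

To compute (3), go through the stages top-down and *replay* their rounds with $\theta_X\delta_X$ in place of $\delta_X$. All terms are nonnegative, so rounding each $\theta_X$ to $O(\log n)$ bits gives relative error $n^{-C}$.

**Sampling.** To expand $X$, choose a round in proportion to its contribution to $z_X$, using prefix sums. Then choose a uniformly random recipe that was live in that round, top-down from the stored counts.

At a rank-$i$ symbol, this means choosing a scale, then one of the $O(2^iP)$ terms of a coefficient of $(UA)U$, then one such term of $UA$, and finally the arc and the two nominal lengths. A derivation has at most $2^{h-i}$ symbols of rank $i$. The time is $2^hPn^{o(1)}=n^{1+o(1)}\varepsilon^{-2}$. This proves Lemma 5. ∎

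## 4. Proof of the tape lemma

### 4.1 A separator

**Lemma 8.** There is $\Gamma=\operatorname{polylog}n$ with the following property. Let $C\subseteq V$ with $|C|\ge2$, and let $\Delta>0$ have polynomially bounded numerator and denominator. In time $|C|^2n^{o(1)}$ one can compute at most $\Gamma$ linear orders of $C$, at most $\Gamma$ *linked sets* of edges of $G[C]$, and a set $Y$ of edges of $G[C]$, such that:

- **(a)** After deleting $Y$ and the linked sets, every strong component of $G[C]$ has at most $|C|/2$ vertices.
- **(b)** $\Pr[e\in Y]\le\Gamma c_e/\Delta$ for every edge $e$.
- **(c)** With high probability, the following holds for each linked set. Take any demands between ordered pairs of its edges such that each $e$ sends at most $u_e$ and receives at most $u_e$. They can be routed in $G[C]$, from tail to tail, with congestion at most $\Gamma$. Each walk used consists of at most $\Gamma$ paths, each of cost at most $\Delta$ and increasing in one of the orders.

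*Proof.* We maintain an edge set $F$ such that (a) holds when $F$ is deleted as well. Initially $F$ contains all edges of $G[C]$. Each phase will reduce its total capacity $u(F)$ by a $1/\operatorname{polylog}n$ fraction. So $F$ is empty after polylogarithmically many phases.

In a phase, choose the power of two $\mu$ for which the edges of $F$ with capacity in $[\mu,2\mu)$ have the largest total capacity. If there is just one such edge, it is trivially a linked set. Remove it from $F$ and end the phase.

Otherwise take all of these edges, or all but one, to get an even number $q$ of *terminals*, each located at its tail. Then $\mu q=\Omega(u(F)/\log n)$.

**The game.** We play at most $T=\Theta(\log^2n)$ rounds. Put $\beta=1/(64T)$. We maintain implicitly a doubly stochastic $q\times q$ matrix $\Pi$, initially $I$. Let $p_i$ be row $i$ of $\Pi-\frac1q\mathbf 1\mathbf 1^\top$.

In each round, draw a random sign vector $\zeta$ and compute $z_i=\langle p_i,\zeta\rangle$. Split the terminals into equal halves $A,A'$ at the median of $z$.

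Use (T1) to find a flow $\varphi$ in $G[C]$, within the capacities $u$, that maximizes $\Delta|\varphi|-c(\varphi)$. Each terminal of $A$ supplies at most $\mu$, and each terminal of $A'$ absorbs at most $\mu$. Do the same with $A$ and $A'$ exchanged. By optimality, each flow is acyclic and all its paths cost at most $\Delta$. Record a topological order of each flow.

Put $M_0=\mu q/2$. If either flow has value below $(1-\beta)M_0$, stop and go to Case 1.

Otherwise, by (T2), compute the sparse matrix $M'$ of terminal-to-terminal amounts in the two flows, divided by $\mu$. Its entries sum to at least $(1-\beta)q$. Add $O(q)$ entries greedily to get a doubly stochastic $M\ge M'$ supported on $(A\times A')\cup(A'\times A)$. Set $\Pi\leftarrow\frac12(I+M)\Pi$.

**Case 1: a flow is small.** Say it is the flow from $A$ to $A'$. LP duality gives potentials $\psi$, which may be truncated to $[0,\Delta]$, with
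$$\mu\sum_{a\in A}\psi(a)+\mu\sum_{a\in A'}(\Delta-\psi(a))+\sum_{e=vw}u_e\,(\psi(w)-\psi(v)-c_e)^+=\Delta|\varphi|-c(\varphi).$$
For $t\in[0,\Delta)$, let $S_t=\{v:\psi(v)\le t\}$. Among the edges $e=vw$ leaving $S_t$, let $K_t$ contain those with $\psi(v)+c_e\le t$, and let $Y_t$ contain the rest. Define
$$Z_t=\mu|A\setminus S_t|+\mu|A'\cap S_t|+u(K_t).$$
For uniform $t$, we have $\Pr[e\in Y_t]\le c_e/\Delta$, and the dual identity gives $\mathbb E Z_t<(1-\beta)M_0$. By Markov's inequality, $Z_t\le(1-\beta/2)M_0$ with probability at least $\beta/2$.

Sample $t$ conditioned on this event, by sweeping through the breakpoints of $Z_t$. Then $\Pr[e\in Y_t]\le2c_e/(\beta\Delta)$. Also, each side of the cut contains terminals of total capacity at least
$$M_0-(Z_t-u(K_t))\ge u(K_t)+\beta M_0/2.$$

Remove from $F$ all edges whose tail lies on the side with fewer vertices, breaking ties arbitrarily. Then add $K_t$ to $F$ and $Y_t$ to $Y$. This decreases $u(F)$ by at least $\beta M_0/2$.

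All edges leaving $S_t$ are now deleted, so each strong component lies on one side. The smaller side has at most $|C|/2$ vertices, and no edge inside the other side was restored. So the invariant holds. Summing the bound on $\Pr[e\in Y_t]$ over phases proves (b).

**Case 2: all $T$ rounds finish.** We first recall why $\Pi$ mixes [14]. For this analysis, imagine that stopped games continue with arbitrary matchings. Let $\Phi=\sum_i\|p_i\|^2$. By convexity, a round decreases $\Phi$ by at least $\frac14\sum_{ij}M_{ij}\|p_i-p_j\|^2$.

By Hoeffding's inequality, there is $\lambda=O(\log n)$ such that $(z_i-z_j)^2\le\lambda\|p_i-p_j\|^2$ for all pairs, except with probability $1/(2q)$. If $\bar z$ is the median, then since $\sum_iz_i=0$,
$$\sum_{ij}M_{ij}(z_i-z_j)^2\ge2\sum_i(z_i-\bar z)^2\ge2\sum_iz_i^2.$$
The sum $\sum_iz_i^2$ has mean $\Phi$ and never exceeds $q\Phi$. So the expected decrease of $\Phi$ is at least $\Phi/(4\lambda)$. After $T$ rounds, with high probability, every entry of $\Pi$ is at least $1/(2q)$.

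Let $\Pi'\le\Pi$ be the same product with each $M$ replaced by $M'$. The demand $\mu\Pi'$ can be routed by following the factors of this product in turn. At each step, at most $\mu$ units are at any terminal. So the congestion is at most $T$, and each walk consists of at most $T$ flow paths.

The entries of $\Pi-\Pi'$ sum to at most $T\beta q=q/64$. Let $X$ contain the terminals whose row sum and column sum in $\Pi-\Pi'$ are both at most $1/16$. Then $|X|\ge q/2$, and $X$ is found by sparse matrix–vector products. Output $X$ as a linked set and remove it from $F$.

It remains to prove (c). Call a pair $(i,j)$ *good* if $\Pi'_{ij}\ge1/(4q)$. Every other pair has $(\Pi-\Pi')_{ij}>1/(4q)$. So a terminal of $X$ has at most $q/4$ pairs that are not good in its row, and at most $q/4$ in its column.

For $i,j\in X$, at least $q/2$ terminals $w$ therefore have both $(i,w)$ and $(w,j)$ good. Spread the demand from $i$ to $j$ evenly over these $w$. Each terminal sends and receives at most $2\mu$, so a good pair carries at most $8\mu/q$. This is at most 32 times its entry in $\mu\Pi'$. Hence the demands are routed with congestion $32T$, using at most $2T$ flow paths per walk. ∎

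### 4.2 The tape

For a parameter $\rho$, define a word $\operatorname{Tape}(C)$ recursively. If $C=\{v\}$, it is the single letter $v$, called the *home* of $v$.

Otherwise call $C$ a *cluster*, and apply Lemma 8 with $\Delta=\rho|C|$. Denote its set $Y$ by $Y_C$. Write out all the linear orders of $C$. Then write the words of the strong components from (a), in topological order.

Each vertex lies in at most $L=\lceil\log_2n\rceil$ clusters, so $\sum_C|C|\le Ln$. Each vertex occurs at most $\Gamma_1=\Gamma L+1$ times, so $|\operatorname{Tape}(C)|\le\Gamma_1|C|$.

For each power of two $\rho$ in a sufficiently wide range $[n^{-O(1)},n^{O(1)}]$, build $\Theta(\log n)$ independent copies of $\operatorname{Tape}(V)$. The final tape concatenates all $\Gamma_2=O(\log^2n)$ copies. The construction takes time $n^{2+o(1)}$.

The remaining steps only show that $f'$ exists. The algorithm does not perform them.

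**Assigning paths to copies.** For a path $p$ of $f$, take $\rho$ with $\rho\le\varepsilon c(p)/(\Gamma^2Ln)<2\rho$. In a copy with this parameter, put
$$\operatorname{pen}(p)=\sum_C|C|\cdot|p\cap Y_C|.$$
Applying (b) conditionally at each recursion depth gives
$$\mathbb E\operatorname{pen}(p)\le L\Gamma c(p)/\rho\le2\Gamma^3L^2n/\varepsilon.$$
With high probability, every path of $f$ has a copy in which its penalty is at most twice this bound. Assign the path to that copy.

**Rerouting.** Put $K=\lceil\Gamma^2\Gamma_2L/\varepsilon\rceil$. Process the linked sets $X$ of the assigned copy in any order. If the current route has more than $2K$ edges of $X$, choose $e$ uniformly from the first $K$ and $e'$ uniformly from the last $K$. Replace the part of the route from the tail of $e$ to the tail of $e'$ by a formal *jump*. Later jumps may erase earlier ones. At the end, each linked set contributes at most $2K$ edges and one jump.

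Average over these choices and sum over the paths of $f$. An edge is chosen for a given role with probability at most $1/K$, and only by paths that contain it. So in the jumps of $X$, each $e$ sends and receives at most $u_e/K$. Route the jumps by (c), with congestion $\Gamma/K$ for each linked set. This defines $f'$.

An edge lies in at most $\Gamma_2L$ clusters over all copies. Its extra load is therefore at most $\Gamma_2L\Gamma^2u_e/K\le\varepsilon u_e$. The cost of the route for $p$ increases by at most $\sum_C\Gamma^2\rho|C|\le\varepsilon c(p)$.

**Span.** Trace the surviving edges between the homes of their endpoints. Suppose such an edge moves left, and let $C$ be the smallest cluster containing both endpoints. By the topological ordering, the edge belongs to $Y_C$ or to a linked set of $C$. It moves at most $\Gamma_1|C|$ positions.

Trace a jump in $C$ by reading each of its paths rightwards in the corresponding order, and then moving to the home of its endpoint. This needs at most $\Gamma+1$ repositionings inside $\operatorname{Tape}(C)$. By the triangle inequality, merging consecutive positions of the same vertex gives a trace of no larger span.

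The total leftward movement is at most
$$\Gamma_1\Big(\operatorname{pen}(p)+\sum_C|C|\,\Gamma\,(2K+\Gamma+1)\Big)=\tilde O(n/\varepsilon).$$
The rightward movement exceeds it by at most $N=\tilde O(n)$. This proves Lemma 4. ∎

## 5. Explicit flows: proof of Theorem 2

The flow $f$ of Theorem 1 is a weighted family of derivations. We sparsify these derivations and then push each source's flow through what remains. In this section, time bounds omit factors $n^{o(1)}\varepsilon^{-O(1)}$.

Forget nominal lengths and arc copies. View each use of rule (2) as two *splits* of *links*:
$$S_i(x,y)\to H_i(x,y')+S_{i-1}(y',y),\qquad H_i(x,y')\to S_{i-1}(x,x')+E(x',y').$$
There are $2h$ kinds of splits. A split is determined by its kind and three positions. Its weight $w$ is its weighted number of occurrences in $f$. The *throughput* $y(v)$ of a link $v$ is defined in the same way. The load of an edge is the total throughput of its $E$-links.

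A *line* is the set of splits of one kind with two of the three positions fixed. The splits of a given link form a line, and the splits producing a given link form a union of lines. Put $\delta=\varepsilon/h$ and $J=\Theta(\delta^{-2}\log n)$.

**Sampling from lines.** Fix a kind of rank $i$, and put $s=\min\{2^i,N\}$. A split $(x,z,y)$ corresponds to the terms $U[x,z]V[z,y]$ of the products in Section 3.4. By the chain rule,
$$w(x,z,y)=\sum_\nu[\xi^P]\;U_\nu[x,z]\,V_\nu[z,y]\,Z_\nu[x,y].$$
Here $\nu$ ranges over the products of this kind in all replays. The matrix $Z_\nu$ is the corresponding derivative matrix, multiplied by the scaling factors of that call. As before, relative errors $n^{-C}$ are harmless.

Up to the omitted factors, there are $n/s$ terms $\nu$. There are $O(Ns)$ nonzero lines, each supported on an interval of $O(s)$ positions.

Cut the tape into blocks of $\lambda=\lceil n^{1/(4-\omega)}\rceil$ positions. If $s\le\lambda$, evaluate all weights directly in time $n^2\lambda$. Otherwise, compute the sum of every line over every block. For each $\nu$, this takes three $\lambda\times\lambda$ products for each of the $O(Ns^2/\lambda^3)$ nearby triples of blocks. The total time is $n^3\lambda^{\omega-3}$.

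Draw $J$ independent splits from every nonzero line, in proportion to $w$. A draw chooses a block and then evaluates its $\lambda$ weights. The total time is $Ns\cdot\lambda n/s$, that is, $n^2\lambda$. Both time bounds equal $n^{2+1/(4-\omega)}$.

Give each drawn split the weight $\big(J\sum_\Lambda1/w(\Lambda)\big)^{-1}$, where $\Lambda$ ranges over the three lines through it. This estimates $w$ without bias, and one draw contributes at most $w(\Lambda)/J$ to any line $\Lambda$. By Chernoff bounds, all line sums are preserved within $1\pm\delta$ with high probability. Only $O(JN^2)$ splits of each kind remain.

**Routing the sources.** For each source we keep amounts on links, viewed as arcs between tape positions. Initially, source $\sigma_x$ has amount $y(v)$ on each link $v=S_h(x,y)$. Amounts on loops $(x,x)$ are discarded whenever they appear. Process the link types in the order $S_h,H_h,\dots,S_1,H_1$, with two steps per type.

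1. *Thin.* For each source independently, consider its links $v$ of this type with amount strictly between $0$ and $y(v)/J$. While they contain an undirected cycle, push flow around it until some amount reaches a bound. Choose the direction randomly so that the expected change is zero. By (T2), this takes near-linear time.
2. *Expand.* Divide the total amount on each link among its sampled splits, in proportion to their sampled weights. Assign the sources to these shares greedily, so that the number of source–split pairs is at most the number of sources on the link plus the number of its splits. Move each amount to the two children of its split.

Both steps preserve every source's net outflow at every position. Amounts can be kept on a grid with $n^{o(1)}$ bits.

Suppose each link expanded so far carried at most $\alpha y(v)$. Since line sums are preserved, a link $v'$ receives at most $\alpha\frac{1+\delta}{1-\delta}\,y(v')$. Thinning replaces amounts by unbiased variables in $[0,y(v')/J]$ that are independent across sources. With high probability, it adds at most $\delta y(v')$ to the total.

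Thus $\alpha$ grows by a factor $1+O(\delta)$ per type, and stays $1+O(\varepsilon)$ throughout.

After thinning, only $O(J)$ sources have amount at least $y(v)/J$ on a link $v$. The other nonzero amounts of each source form a forest. So each type has $O(JN^2)$ nonzero amounts, and both steps take time $n^2$.

At the end only $E$-links carry flow. Mapping positions to vertices gives an explicit flow for each source, with the commodity values of $f$. The total load of each edge is at most $(1+O(\varepsilon))f(e)$, so the cost is at most $(1+O(\varepsilon))B$. Scaling down proves Theorem 2. ∎
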